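\documentclass[10pt,letterpaper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Dcal}{\mathcal{D}}
\newcommand{\Bcal}{\mathcal{B}}
\newcommand{\Kcal}{\mathcal{K}}
\newcommand{\Ucal}{\mathcal{U}}
\newcommand{\eps}{\epsilon}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Cal}{\operatorname{Cal}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\step}[1]{\par\medskip\noindent\textbf{#1}}

\title{A smooth Reeb flow on the three-sphere\\ with only hyperbolic periodic orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
A non-degenerate periodic orbit of a three-dimensional Reeb flow is elliptic, positive hyperbolic or negative hyperbolic. Shibata proved that the second type must occur once there are three simple orbits. We show that the first type need not occur, even on the standard three-sphere. We construct a $C^\infty$ dynamically convex star-shaped hypersurface in $\R^4$ whose closed characteristics are all hyperbolic. We also construct $C^\infty$ area-preserving diffeomorphisms of the disc and of the two-sphere whose periodic points are all hyperbolic. The examples are infinite towers of nested periodic discs, and the main difficulty is to make such a tower smooth. We use an induction in which each stage stretches the discs of the next stage, so that very small shears have a large effect on them.
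\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{Background and the main results}

Let $\lambda$ be a contact form on a closed connected three-manifold $Y$. The linearized return map of a periodic Reeb orbit is an area-preserving linear map of a plane. The orbit is \emph{positive hyperbolic} if the trace of this map is greater than $2$, \emph{negative hyperbolic} if it is less than $-2$, and \emph{elliptic} if it lies in $(-2,2)$. We ask which of these types must occur.

Suppose that $\lambda$ is non-degenerate. By a theorem of Hutchings and Taubes \cite{HT}, if all orbits are elliptic, then there are exactly two simple ones, and $Y$ is $S^3$ or a lens space. Cristofaro-Gardiner, Hutchings and Pomerleano \cite{CHP} found a positive hyperbolic orbit when $b_1(Y)>0$, and asked about the other manifolds. Asaoka and Shibata \cite{AS} treated flows whose stable and unstable manifolds are transverse. Shibata \cite{S} then showed that a simple positive hyperbolic orbit exists whenever there are at least three simple orbits. The main case in his proof is that of a rational homology sphere without elliptic orbits.

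Whether this case occurs on the standard sphere is a form of an old stability problem. The Reeb flows of the standard contact structure on $S^3$ are the characteristic flows of star-shaped hypersurfaces in $\R^4$. It is conjectured that every smooth compact convex hypersurface has a closed characteristic whose multipliers lie on the unit circle; see \cite{E2} and the introduction of \cite{LO}. Ekeland \cite{E1} proved this under a pinching condition. Dell'Antonio, D'Onofrio and Ekeland \cite{DDE} proved it for centrally symmetric hypersurfaces. Long \cite{L} showed that a counterexample has infinitely many simple closed characteristics.

The symplectically invariant substitute for convexity is due to Hofer, Wysocki and Zehnder \cite{HWZ}. A star-shaped hypersurface in $\R^4$ is \emph{dynamically convex} if every periodic orbit has Conley--Zehnder index at least $3$. Under this condition, Abreu and Macarini \cite{AM} found a non-hyperbolic orbit in the symmetric case. \c{C}ineli, Ginzburg and G\"urel \cite{CGG} found elliptic orbits, in all dimensions, when there are finitely many simple orbits.

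The same question arises for area-preserving maps. A $C^1$-generic such map of $S^2$ has elliptic periodic points \cite{N}. For geodesic flows on $S^2$, see \cite{CO}. Katok's smooth Bernoulli maps of the disc and the sphere \cite{K} are non-uniformly hyperbolic, but they have degenerate periodic points. To our knowledge, no $C^\infty$ example with only hyperbolic periodic orbits was known, either on the standard $S^3$ or among area-preserving maps of $S^2$.

Our main result is the following.

\begin{theorem}\label{thm:main}
There is a $C^\infty$ dynamically convex star-shaped hypersurface in $\R^4$ all of whose closed characteristics are hyperbolic. It can be chosen arbitrarily $C^1$-close to the ellipsoid $\{|w|^2+2|\zeta|^2=2\}\subset\C^2$.
\end{theorem}

The contact form of this hypersurface is non-degenerate and has no elliptic orbit. Its index $3$ orbit constructed below is negative hyperbolic, and positive hyperbolic orbits occur as well, as \cite{S} requires. The theorem also shows that the symmetry assumption in \cite{AM} and the finiteness assumption in \cite{CGG} cannot be dropped. We do not claim that the hypersurface is convex. So the conjecture for smooth convex hypersurfaces is not decided here, but dynamical convexity and smoothness cannot suffice to prove it.

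The same construction answers the question for maps.

\begin{theorem}\label{thm:surface}
The closed disc and the two-sphere admit $C^\infty$ area-preserving diffeomorphisms all of whose periodic points are hyperbolic.
\end{theorem}

\subsection{Idea of the proof and organization}

We start with a model map of the disc. It permutes three small discs cyclically by translations. We call them islands. Every periodic point in the open region between the islands is hyperbolic. We put a small copy of the model into one island, a smaller copy into one of the new islands, and so on. The periods of the islands tend to infinity, so their intersection contains no periodic point. A small final perturbation takes care of the boundary circles.

The difficulty is smoothness. An island of period $q$ has radius at most $q^{-1/2}$. Suppose that we spread a rescaled copy of the model evenly over its $q$ images. The $C^r$-size of this perturbation is then at least of order $q^{(r-3)/2}$. So the direct construction diverges for $r\ge3$.

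We get around this in three steps.

First, suppose that the dynamics stretches a tiny island into a long thin strip and later restores it. A $C^r$-small shear applied to the strip acts on the island as a shear of size one. It also acts far from the island. We arrange that this far effect cancels exactly in a commutator of a vertical and a horizontal shear.

Second, $N$ such commutators approximate the model with an error smaller than any given power of $1/N$. An error of this size can be corrected directly.

Third, the stretching is itself a large motion, and it must be produced by the previous stage. One stretching acts on all the images of the new island at the same time, and each image gives one commutator. So a stage provides many more commutators than it uses, and the induction closes.

Several ingredients come from earlier work. Towers of periodic discs were used by Bowen and Franks \cite{BF} and by Franks and Young \cite{FY} to construct $C^1$ and $C^2$ Kupka--Smale maps without sinks or sources. Smooth examples of that kind were found by renormalization of dissipative maps \cite{GST}. Our model uses Katok's slow-down \cite{K} and the cone criterion of Wojtkowski \cite{W}. Islands bounded by saddle connections appear in \cite{P,BT}. Approximation by compositions of shear-like maps, and the amplification of small perturbations near a saddle, appear in \cite{Tu,GTS,BT}. Our iteration of commutators resembles the Solovay--Kitaev algorithm \cite{DN}. The passage from a disc map to a Reeb flow is in the spirit of \cite{ABHS,AGZ}. The new part is the induction of Sections~\ref{sec:amplify}--\ref{sec:tower}, which gives a $C^\infty$ tower with exactly prescribed return maps.

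Section~\ref{sec:prelim} fixes notation, and Section~\ref{sec:model} defines the model. Sections~\ref{sec:amplify}, \ref{sec:approx} and \ref{sec:tower} carry out the three steps above. Section~\ref{sec:circles} treats the boundary circles. The two theorems are proved in Section~\ref{sec:mainproof}.

\section{Preliminaries}\label{sec:prelim}
\subsection{Area-preserving maps of the plane}

We identify $\R^2$ with $\C$ and use the area form $dx\wedge dy$. A function $H$ has Hamiltonian vector field $X_H=(H_y,-H_x)$ and flow $\phi_H^t$. Let $D$ be the closed unit disc. Let $\Dcal$ be the group of compactly supported area-preserving $C^\infty$ diffeomorphisms of $\R^2$.

Put $[f]_r=\|f-\id\|_{C^r}$. For $c\in\C$ and $0<\ell\le1$, define the rescaled copy
\[
 f^{c,\ell}(z)=c+\ell f\bigl((z-c)/\ell\bigr).
\]
Then $[f^{c,\ell}]_r\le\ell^{-r}[f]_r$.

We use two consequences of the chain rule. If $\sum_i[f_i]_r\le1$, then $[f_n\cdots f_1]_r\le c_r\sum_i[f_i]_r$, with $c_r$ independent of $n$. If $\sum_i[f_i]_{r+1}\le1$, then
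\begin{equation}\label{eq:product}
 \Bigl\|f_n\cdots f_1-\id-\sum_i(f_i-\id)\Bigr\|_{C^r}\le c_r\Bigl(\sum_i[f_i]_{r+1}\Bigr)^2 .
\end{equation}
We write $[f,g]=fgf^{-1}g^{-1}$. One checks directly that
\begin{equation}\label{eq:support}
 \supp[f,g]\subset I\cup f(I)\cup g(I),\qquad I=\supp f\cap\supp g.
\end{equation}

For $f\in\Dcal$, let $S_f$ be the compactly supported function with $dS_f=f^*(x\,dy)-x\,dy$. The Calabi invariant $\Cal(f)=\int S_f$ is a homomorphism $\Dcal\to\R$. We have $\Cal(\phi_H^1)=0$ if $H$ has compact support and mean zero. If $f$ is supported in $D$, then $\Cal(f)$ does not change under conjugation by an area-preserving diffeomorphism of $D$.

We also use the following consequence of theorems of Smale \cite{Sm} and Moser \cite{M}. An element of $\Dcal$ supported in an open disc or square is the time-one map of a smooth time-dependent Hamiltonian with compact support in that disc or square.

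\subsection{Hyperbolicity and rotation numbers}

Let $Q$ be a field of quadratic forms on an invariant open set of $f$. Suppose that
\begin{equation}\label{eq:cone}
 Q(Df\,\xi)>Q(\xi)\qquad\text{for every tangent vector }\xi\ne0.
\end{equation}
Then every periodic point in this set is hyperbolic. Indeed, \eqref{eq:cone} also holds for the Hermitian extension of $Q$. It therefore excludes an eigenvector of $Df^m$ whose eigenvalue has modulus one.

A \emph{lift} of $Df$ is a continuous lift to the universal cover of $SL(2,\R)$. This cover acts on the real line of angles. The \emph{rotation number} of one of its elements is the translation number of the action, divided by $2\pi$. If $f^m(z)=z$, let $\rho(z)$ be the rotation number of the lifted $Df^m(z)$, divided by $m$. It is invariant under conjugation by a map whose derivative has a lift. For $f\in\Dcal$ we use the lift which is trivial near infinity. The Conley--Zehnder index of a hyperbolic orbit is twice its rotation number.

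\section{The model maps}\label{sec:model}
\subsection{Construction}

Let $A=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$. Its eigenvalues are $e^{\pm\kappa}$, with $e^{2\kappa}<7$. It acts on the quotient of the torus $\R^2/L\Z^2$ by $-1$. This quotient is a sphere with four singular points. The map $A$ fixes the image $p_\infty$ of the origin. It permutes the other three cyclically, say $Ap_l=p_{l+1}$ for $l\in\Z/3$.

Let $s=s_1+is_2$ be positively oriented orthonormal coordinates in which $A$ is $\operatorname{diag}(e^\kappa,e^{-\kappa})$. We center them at any of the four points. On the quotient they are defined up to sign. We use the area form $2\,ds_1\wedge ds_2$.

Fix a small $b>0$. At each singular point, replace the set $\{|s|^2<100b\}$ by a disc $\{|z|^2<101b\}$. We write $u=|z|^2$ and $\vartheta=\arg z$, and we glue along $\{u>2b\}$ by $|s|^2=u-b$ and $2\arg s=\vartheta$. The result is a smooth sphere whose area form is $dx\wedge dy$ in the four charts.

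Remove the open disc $\{u<b/2\}$ from the chart at $p_\infty$. Choose $L$ so that the remaining closed disc has area $\pi$. By Moser's argument, we can identify it with $D$ by an area-preserving map with two further properties. Near the center of the chart at $p_l$, the identification is $z\mapsto e_l+z$, where
\[
 e_0=0,\qquad e_1=1/4,\qquad e_2=-1/4.
\]
Near the boundary, the coordinate $\zeta$ of $D$ is given by
\begin{equation}\label{eq:collar}
 u=b/2+1-|\zeta|^2,\qquad \vartheta=-\arg\zeta.
\end{equation}
We use \eqref{eq:collar} to extend the coordinates $(u,\vartheta)$ at $p_\infty$ to all $|\zeta|\ge1$. Fix $0<\mu\le1/100$ so small that $\mu^2<b$ and that the formula $z\mapsto e_l+z$ holds for $|z|\le2\mu$.

A \emph{profile} is a smooth convex function $g$ on an interval $[u_0,\infty)$ such that $g(u_0)=0$, $g'>0$ on $(u_0,\infty)$, and $g(u)=u-b$ for $u\ge2b$. Take one profile, with $u_0\ge0$, for the three points $p_l$, and one for $p_\infty$. The \emph{open zone} is the set where $u>u_0$ in each of the four charts. The equations
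\begin{equation}\label{eq:s}
 |s|^2=g(u),\qquad 2\arg s=\vartheta
\end{equation}
identify it with the quotient of the torus minus the singular points.

In each chart, consider the Hamiltonian $\kappa g(u)\sin\vartheta$. In the coordinates \eqref{eq:s} its vector field is
\begin{equation}\label{eq:slow}
 \kappa\,\psi(|s|^2)\,(s_1,-s_2),\qquad \psi=g'\circ g^{-1}.
\end{equation}
The function $\psi$ is positive and non-decreasing, and $\psi=1$ for $|s|^2\ge b$. The \emph{model map} $P$ of the two profiles is defined as follows. On $\{u\le9b\}$ in the chart at $p$, it is the time-one map of this Hamiltonian, followed by the identification with the chart at $Ap$. Elsewhere it is $A$. The two definitions agree for $|s|^2>7b$. Thus $P$ is an area-preserving diffeomorphism of the closed zone.

We now fix a family of profiles. Let $\gamma:\R\to[0,1]$ be smooth, with $\gamma=0$ on $(-\infty,0]$, $\gamma'>0$ on $(0,1)$ and $\gamma(t)+\gamma(1-t)=1$. For $\tau^2<b$, put
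\[
 g_\tau(u)=\int_0^u\gamma\Bigl(\frac{v-\tau^2}{2b-2\tau^2}\Bigr)\,dv .
\]
This function vanishes for $u\le\tau^2$ and is a profile with $u_0=\tau^2$. Put $g_\infty=g_{\sqrt{b/2}}$.

For $0\le\tau\le\mu$, let $P_\tau$ be the model map of $g_\tau$ and $g_\infty$. Its closed zone $Z_\tau$ is $D$ minus the interiors of the three \emph{islands} $e_l+\tau D$. We extend $P_\tau$ by the identity outside $D$, and by the translation from $e_l+\tau D$ to $e_{l+1}+\tau D$ on the islands.

\begin{lemma}\label{lem:model}
The maps $P_\tau$, $0\le\tau\le\mu$, form a smooth family in $\Dcal$. They satisfy $\Cal(P_\tau)=0$, and $\rho=0$ on the islands.
\end{lemma}

\begin{proof}[\bf Proof of Lemma~\ref{lem:model}]
The function $g_\tau(u)$ is smooth in $(\tau,u)$ and vanishes for $u\le0$. Hence $g_\tau(|z|^2)\sin\arg z$ is smooth in $(\tau,z)$, also at $z=0$. This gives the first assertion.

The rotation $s\mapsto is$ of the torus conjugates $A$ to $A^{-1}$ and fixes the origin. It permutes the charts and acts in them by $z\mapsto-z$. This changes the sign of $\kappa g(u)\sin\vartheta$. So it induces an area-preserving diffeomorphism of $D$ which permutes the islands and conjugates $P_\tau$ to $P_\tau^{-1}$. Both numbers in the lemma are therefore equal to their negatives.
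\end{proof}

We will need to modify these profiles. Let $g$ be $g_\tau$ or $g_\infty$, and let $u_1\le u_0$. For small $\delta>0$, let $\chi$ be a cutoff function equal to $1$ on $(-\infty,u_0+\delta/2]$ and to $0$ on $[u_0+\delta,\infty)$. Since $g''>0$ on $[u_0+\delta/2,u_0+\delta]$, the function
\begin{equation}\label{eq:modify}
 g(u)+\frac{\alpha}{\kappa}\,\chi(u)\,(u-u_1)
\end{equation}
is a profile on $[u_1,\infty)$ for all sufficiently small $\alpha>0$.

\subsection{Periodic points of the model}

\begin{lemma}\label{lem:hyperbolic}
For any two profiles, $Q=ds_1^2-ds_2^2$ satisfies \eqref{eq:cone} on the open zone. Hence all periodic points of $P$ in the open zone are hyperbolic.
\end{lemma}

\begin{proof}[\bf Proof of Lemma~\ref{lem:hyperbolic}]
The inequality is clear for $A$. Along the linearized flow of \eqref{eq:slow},
\[
 \frac{d}{dt}Q(\xi)=2\kappa\bigl(\psi|\xi|^2+2\psi'\langle s,\xi\rangle^2\bigr)>0 .\qedhere
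\]
\end{proof}

The next lemma is needed only for dynamical convexity. Near each of the three inner boundary circles, $P$ is a flow map followed by a translation. So $DP$ has a lift on the zone. We normalize it so that near the outer boundary it is the lift given by the flow.

\begin{lemma}\label{lem:rotation}
For any two profiles, every periodic point of $P$ in the open zone satisfies $|\rho|\le3/2$.
\end{lemma}

\begin{proof}[\bf Proof of Lemma~\ref{lem:rotation}]
Let $a(z)\in\R/\pi\Z$ be the angle between the horizontal direction of the plane and the line $\{ds_2=0\}$ at $z$. Apply the lifted $DP(z)$ to this line. The image lies in the cone $\{Q>0\}$. Turn it inside this cone to $\{ds_2=0\}$. The total change of angle is a continuous function $\theta(z)$ with $\theta\equiv a\circ P-a$ modulo $\pi$. Since the cones are invariant, $2\pi\rho$ is the average of $\theta$ over a periodic orbit.

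Cut the zone along the images of the three segments which join the origin to the half periods in the directions $(1,0)$, $(0,1)$ and $(1,1)$. The line field has index $1/2$ around each $p_l$. So $a$ has a real branch $a_0$ off the cuts, which jumps by $\pi$ across each cut. The function
\[
 n=(\theta-a_0\circ P+a_0)/\pi
\]
is defined off the cuts and their preimages, and takes integer values.

It is enough to prove $|n|\le3$. Indeed, let $m$ be a multiple of the period of a periodic point, and approximate this point by points whose orbits avoid the cuts. Since $a_0$ is locally bounded, the sum of $\theta$ over $m$ steps has absolute value at most $3\pi m+O(1)$. Now let $m\to\infty$.

On $\{u\le9b\}$ in the chart at $p_\infty$, the number $\theta(z)$ is the change of $a$ along the trajectory from $z$ to $P(z)$. Hence $n(z)$ is the intersection number of this trajectory with the cuts. The rays $\vartheta=0$ and $\vartheta=\pi$ are invariant, and the cuts are three other rays. So $|n|\le3$ there, and $n=0$ on the invariant rays.

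Next, let $n_A$ be the function which has the jumps that $n$ would have for the linear map $A$, and which vanishes on these two rays near $p_\infty$. The preimages of the cuts under $A$ have directions $(1,-1)$, $(-1,2)$ and $(0,1)$. The two jumps in direction $(0,1)$ cancel. The segments of directions $(1,1)$ and $(1,-1)$ form a simple closed curve on the sphere. So do those of directions $(1,0)$ and $(-1,2)$. Each curve contributes a function with two consecutive values, one of which is zero. Hence $|n_A|\le2$.

Outside the set $\{u\le9b\}$ at $p_\infty$, we have $P(z)=A(z)$ except in the charts at the $p_l$. There, $P(z)$ and $A(z)$ are joined by an arc of a trajectory of \eqref{eq:slow}. Comparing jumps, we see that $n-n_A$ is, up to sign, the intersection number of this arc with the cuts. Such a chart contains only one cut, and the arc does not cross the invariant rays. So $|n-n_A|\le1$, and $|n|\le3$.
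\end{proof}

\section{Amplification of small perturbations}\label{sec:amplify}

For $\Psi,\Phi\in C_c^\infty(\R)$, consider the shears
\[
 V_\Psi(x,y)=(x,\,y-\Psi'(x)),\qquad U_\Phi(x,y)=(x+\Phi'(y),\,y).
\]
They are the time-one maps of $\Psi(x)$ and $\Phi(y)$. A \emph{switch} is a map $C=[V_\Psi,U_\Phi]^{\pm1}$, where $\Psi$ and $\Phi$ are supported in $[-7,7]$ and $|\Psi'|,|\Phi'|\le1$. We regard $\Psi$ and $\Phi$ as part of the switch, and put
\[
 \|C\|_r=\max\bigl(\|\Psi\|_{C^{r+1}},\|\Phi\|_{C^{r+1}}\bigr).
\]
By \eqref{eq:support}, a switch is supported in $[-8,8]^2$. The identity is a switch.

Fix a smooth odd function $w$ such that $w(x)=x$ for $|x|\le1/4$, $w>0$ on $(0,1)$, and $w=0$ on $[1,\infty)$. Let $\varphi^t$ be the flow of the Hamiltonian $w(x)w(y)$, so that
\[
 \dot x=w(x)w'(y),\qquad \dot y=-w'(x)w(y).
\]
It is supported in $[-1,1]^2$, and $\Cal(\varphi^t)=0$. In the square $\Lambda=[-\frac14,\frac14]^2$ it is the linear flow $(e^tx,e^{-t}y)$.

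The next lemma produces a tiny copy of a switch from perturbations which are small in $C^r$.

\begin{lemma}\label{lem:amplify}
For each $r\ge2$ there are constants $T_0(r)$ and $c_r$ with the following property. Let $T\ge T_0(r)$ and $\eta=e^{-(1+1/r)T}$. Let $C$ be a switch with $c_re^{-T}\|C\|_r\le1$. Then there are $\beta_1,\dots,\beta_5\in\Dcal$, supported in $[-1,1]^2$, such that $[\beta_a]_r\le c_re^{-T}\|C\|_r$ and
\begin{equation}\label{eq:amplify}
 \varphi^{-T}\beta_5\,\varphi^{2T}\beta_4\,\varphi^{-2T}\beta_3\,\varphi^{2T}\beta_2\,\varphi^{-2T}\beta_1\,\varphi^{T}=C^{0,\eta}.
\end{equation}
\end{lemma}

\begin{proof}[\bf Proof of Lemma~\ref{lem:amplify}]
Put $d=e^{-T/r}$, so that $\eta=de^{-T}$. Let $\Omega_d=[-7d,7d]^2$.

We first show that, for large $T$, a backward trajectory starting in $\Omega_d$ stays in the strip $\{|x|\le1/4\}$ for time $T$. In this strip, $\dot y=-w(y)$ and $\dot x=xw'(y)$. So in backward time $|y|$ is non-decreasing, and $\log|x|$ has derivative $-w'(y)$. We have $w'=1$ on $[-\frac14,\frac14]$. Since $w'(\pm1)=0$, there is $y_1<1$ such that $w'(y)\ge-1/(2r)$ for $|y|\ge y_1$. The time spent in $\{1/4\le|y|\le y_1\}$ is bounded in terms of $r$. Hence, up to time $T$, the number $|x|$ is at most a constant times $e^{T/2r}d=e^{-T/2r}$. This proves the claim.

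Let $\chi$ be supported in $[-2,2]$ and equal to $1$ on $[-1,1]$. Define
\[
 H_1=\eta^2\Psi(x/d)\chi(y/d),\qquad H_2=\eta^2\chi(x/d)\Phi(y/d).
\]
Both are supported in $\Omega_d$. Their $C^{r+1}$-norms are at most a constant times
\[
 \eta^2d^{-r-1}\|C\|_r\le e^{-T}\|C\|_r .
\]
So their time-one maps $\hat V$ and $\hat U$, and the inverses of these, satisfy the bound required of the $\beta_a$.

The map $V=\varphi^{-T}\hat V\varphi^T$ is generated by $H_1\circ\varphi^T$. By the claim, this function is supported in $\{|x|\le1/4\}$. Moreover,
\[
 H_1\circ\varphi^T=\eta^2\Psi(x/\eta)\qquad\text{on }\Lambda .
\]
To see this, take a point of $\Lambda$ at which one of the two sides is nonzero. In both cases its forward trajectory stays in $\{|x|\le1/4\}$ for time $T$. Then $|y|$ does not increase, so the trajectory stays in $\Lambda$. The identity now follows from the linear formula for $\varphi^T$.

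Exchanging $x$ and $y$ reverses the flow. So $U=\varphi^T\hat U\varphi^{-T}$ is generated by a function which is supported in $\{|y|\le1/4\}$ and equals $\eta^2\Phi(y/\eta)$ on $\Lambda$.

The supports of $V$ and $U$ therefore meet only in $\eta[-7,7]^2$. On $\eta[-11,11]^2$ these maps are the rescaled shears $V_\Psi^{0,\eta}$ and $U_\Phi^{0,\eta}$. By \eqref{eq:support}, we obtain $[V,U]=[V_\Psi,U_\Phi]^{0,\eta}$ on the whole plane. For $C=[V_\Psi,U_\Phi]$, take
\[
 (\beta_5,\dots,\beta_1)=(\hat V,\hat U,\hat V^{-1},\hat U^{-1},\id).
\]
For the inverse commutator, take $(\id,\hat U,\hat V,\hat U^{-1},\hat V^{-1})$.
\end{proof}

\section{Approximation by switches}\label{sec:approx}

Let $\Bcal$ be the set consisting of $\varphi^{1}$, $\varphi^{-1}$ and the maps $P_\tau$ with $0\le\tau\le\mu$. Put $\Omega=(-2,2)^2$.

\begin{proposition}\label{prop:approx}
For all $r$ and $p$ there is $N_0(r,p)$ with the following property. For $N\ge N_0(r,p)$, every $G\in\Bcal$ can be written as
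\[
 G=E\,C_N\cdots C_1 .
\]
Here the $C_i$ are switches with $\|C_i\|_r\le1$, and $E\in\Dcal$ is supported in $\Omega$ and satisfies $[E]_r\le N^{-p}$.
\end{proposition}

\begin{proof}[\bf Proof of Proposition~\ref{prop:approx}]
We use a small parameter $\eps$. The symbol $O(\eps^m)$ denotes a bound in every $C^k$-norm. The constant may depend on $k$, but not on $\eps$, on $G$ or on any running index. We call a family in $\Dcal$ \emph{admissible} if its members have Calabi invariant zero and are supported in one compact subset of $\Omega$.

\step{Step 1. A generating function.}
Let $v=\id+O(\eps^m)$ be admissible, with $m\ge1$. Write $v-\id=(v_1,v_2)$ and put $h=S_v-xv_2$. Then $h$ is supported in a fixed closed square in $\Omega$, and
\[
 dh=v_1\,dy-v_2\,dx+v_1\,dv_2 .
\]
Hence $h=O(\eps^m)$ and $v=\id+X_h+O(\eps^{2m})$. Integration by parts gives
\[
 0=\Cal(v)=\int h+\int xv_2=2\int h+O(\eps^{2m}).
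\]
After subtracting a multiple of a fixed bump function, we may assume that $\int h=0$. Then
\[
 h=\partial_xh_1+\partial_yh_2,
\]
where $h_1,h_2=O(\eps^m)$ are supported in a fixed closed square in $\Omega$. Explicitly, let $\bar h(y)=\int h\,dx$, and let $\gamma$ be a bump function of integral one. Take $h_1=\int_{-\infty}^x(h-\gamma\bar h)$ and $h_2=\gamma(x)\int_{-\infty}^y\bar h$.

\step{Step 2. Improving the order.}
We claim that there is a product $\Pi$ of $O(\eps^{-1/2})$ switches, whose functions are $O(\eps^{m/4})$, such that $v\Pi^{-1}$ is admissible and
\begin{equation}\label{eq:improve}
 v\Pi^{-1}=\id+O(\eps^{5m/4}).
\end{equation}

Choose $\chi,\chi_1\in C_c^\infty(-2,2)$ such that $\chi(x)\chi(y)=1$ on the supports of $h_1$ and $h_2$, and $\chi_1=1$ on $\supp\chi$. Expand $h_1$ and $h_2$ in real Fourier series on $[-2,2]^2$, and multiply by $\chi(x)\chi(y)$. The coefficient of frequency $\nu$ is $O(\eps^m(1+|\nu|)^{-l})$ for every $l$. Discard the terms with $|\nu|>\eps^{-1/4}$. This changes $h$ by $O(\eps^{2m})$.

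There remain $O(\eps^{-1/2})$ terms of $h$. Each is the derivative in $x$ or in $y$ of a product $\gamma_1(x)\gamma_2(y)$. Up to sign, such a term is the Poisson bracket of this product with $\chi_1(x)\cdot y\chi_1(y)$ or with $x\chi_1(x)\cdot\chi_1(y)$. We distribute the Fourier coefficient evenly among the four factors. The term then has the form
\begin{equation}\label{eq:bracket}
 \{\gamma_1(x)\gamma_2(y),\ \gamma_3(x)\gamma_4(y)\},
\end{equation}
where the $\gamma_i$ are supported in $\supp\chi_1$ and are $O(\eps^{m/4}(1+|\nu|)^{-l})$ for every $l$.

For $i=1,2$, let $\Psi_i$ be the compactly supported primitive of $\gamma_i(x)-\gamma_i(x-5)$. For $i=3,4$, let it be that of $\gamma_i(x)-\gamma_i(x+5)$. For small $\eps$, the maps
\[
 C=[V_{\Psi_1},U_{\Psi_2}],\qquad C'=[V_{\Psi_3},U_{\Psi_4}]
\]
are switches.

By Taylor's formula, the commutator of two maps $\id+Y_1$ and $\id+Y_2$ is $\id+DY_1\cdot Y_2-DY_2\cdot Y_1$, up to terms of third order in $Y_1$ and $Y_2$. So the leading terms of $C-\id$ and $C'-\id$ are, up to sign, the Hamiltonian vector fields of $\Psi_1'(x)\Psi_2'(y)$ and $\Psi_3'(x)\Psi_4'(y)$. The first function is supported in four squares with centers in $\{0,5\}^2$. The second is supported in four squares with centers in $\{0,-5\}^2$. Only the squares centered at the origin overlap. Hence the bracket of these two functions is \eqref{eq:bracket}.

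After changing the sign of $\gamma_1$ if necessary, we obtain
\[
 [C,C']=\id+X_{\{\gamma_1\gamma_2,\,\gamma_3\gamma_4\}}+O\bigl(\eps^{5m/4}(1+|\nu|)^{-l}\bigr)
\]
for every $l$, where the bracket denotes the given term of $h$. The map $[C,C']$ is a product of four switches. Its Calabi invariant is zero, because it is a commutator in $\Dcal$. By \eqref{eq:support}, it is supported within distance $O(\eps^{m/4})$ of $(\supp\chi_1)^2$.

Let $\Pi$ be the product of these maps over all the terms. The errors are summable in $\nu$. By \eqref{eq:product}, $\Pi=\id+X_h+O(\eps^{5m/4})$. This proves \eqref{eq:improve}.

\step{Step 3. Subdivision of an isotopy.}
Each $G\in\Bcal$ is the end point of a path $G_t$, $0\le t\le1$, with $G_0=\id$. We can choose these paths to form an admissible family which is uniformly Lipschitz in $t$ in every $C^k$-norm. For $\varphi^{\pm1}$ this is clear. For $P_0$, take a smooth isotopy supported in $\Omega$, and correct its Calabi invariant by a fixed flow. For $P_\tau$, continue along the family of Lemma~\ref{lem:model}.

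Let $\eps=1/n$, and put $v_k=G_{k/n}G_{(k-1)/n}^{-1}$. Then $G=v_n\cdots v_1$ and $v_k=\id+O(\eps)$. We apply Step 2 a fixed finite number of times. This gives $v_k=E_k\Pi_k$, where $\Pi_k$ is a product of $O(\eps^{-1/2})$ switches and $E_k=\id+O(\eps^{2p+2})$.

Let $\tilde E_k$ be the conjugate of $E_k^{-1}$ by $v_n\cdots v_{k+1}=GG_{k/n}^{-1}$. Then
\[
 \Pi_n\cdots\Pi_1=\tilde E_n\cdots\tilde E_1\,G .
\]
The conjugating maps and their inverses are bounded in $C^\infty$. Hence $G=E\,\Pi_n\cdots\Pi_1$, where $E=\id+O(\eps^{2p+1})$ is supported in $\Omega$. We have used $O(n^{3/2})$ switches, and their functions are $O(\eps^{1/4})$. Take $n=\lfloor\sqrt N\rfloor$, and add identity switches to reach the number $N$.
\end{proof}

We will apply the proposition to many copies at once. Let $0<\ell\le1$. Let $X\subset\R$ be a finite set whose points are at least $20\ell$ apart and which satisfies $X+[-7\ell,7\ell]\subset[-7,7]$. For $f$ supported in $[-8,8]^2$, put
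\[
 f^{X,\ell}=\prod_{c\in X}f^{c,\ell}.
\]
The factors have disjoint supports, so $f\mapsto f^{X,\ell}$ is a homomorphism. If $C$ is a switch with functions $\Psi$ and $\Phi$, then $C^{X,\ell}$ is a \emph{single} switch. Its functions are $\sum_{c\in X}\ell^2\Psi((x-c)/\ell)$ and $\ell^2\Phi(y/\ell)$.

For $G\in\Bcal$, we call $G^{X,\ell}$ a \emph{block of scale $\ell$}. By Proposition~\ref{prop:approx}, for $N\ge N_0(r,p)$ every such block has the form
\begin{equation}\label{eq:block}
 E\,C_N\cdots C_1,\qquad \|C_i\|_r\le\ell^{-r},\qquad [E]_r\le\ell^{-r}N^{-p},
\end{equation}
with $E$ supported in $[-8,8]^2$. The number $N$ does not depend on the size of $X$. This is what makes the induction in the next section close.

\section{A smooth tower}\label{sec:tower}

We say that $f\in\Dcal$ has the \emph{floor} $(\sigma,q,\tau)$ if the discs $f^m(\sigma D)$, $0\le m<q$, are pairwise disjoint and
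\[
 f^q=P_\tau^{0,\sigma}\qquad\text{on }\sigma Z_\tau .
\]
Here $\tau>0$. Then $f^q$ preserves $\sigma D$, and the island $\sigma\tau D$ has period $3q$. The floor persists if we compose $f$ with a map supported in the orbit of this island.

\begin{theorem}\label{thm:tower}
There are numbers $\tau_i\in(0,\mu]$, $i\ge0$, and a map $f\in\Dcal$ supported in $D$ which has the floors $(\sigma_i,3^i,\tau_i)$ for all $i\ge0$. Here $\sigma_0=1$ and $\sigma_{i+1}=\sigma_i\tau_i$.
\end{theorem}

\subsection{Programs}

For $j\ge2$ and $0<\tau\le\mu$, define the finite tower
\[
 F_{j,\tau}=P_\tau^{0,\mu^{j-1}}\circ P_\mu^{0,\mu^{j-2}}\circ\cdots\circ P_\mu^{0,\mu}\circ P_\mu .
\]
Write $F=F_{j,\tau}$, $k=3^{j-1}$ and $\Delta=\mu^{j-1}D$. Induction on $j$ gives the following facts. The map $F$ has the floors $(\mu^i,3^i,\mu)$ for $0\le i<j-1$. For $0\le m<k$, the map $F^m$ is, on $\Delta$, the translation by a real number $c_m$ with $|c_m|<1/2$. The discs $c_m+\Delta$ are pairwise disjoint. Finally, $F^k=P_\tau^{0,\mu^{j-1}}$ on $\Delta$.

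Given integers $j\ge2$, $T\ge1$ and $r\ge2$, put
\[
 \ell=\mu^j,\qquad \eta=e^{-(1+1/r)T},\qquad F=F_{j,\mu\eta}.
\]
The innermost island of $F$ is then $\ell\eta D$. Let $X=\{c_0,\dots,c_{k-1}\}$ and $S=(\varphi^T)^{X,\ell}$. The points of $X$ are at least $200\ell$ apart. The \emph{program} $W(j,T,r)$ is the sequence
\[
 (G_1,\dots,G_7)=(S,\ S^{-2},\ S^{2},\ S^{-2},\ S^{2},\ S^{-1},\ F).
\]
Its members are supported in $D$, and $G_7\cdots G_1=F$. Each $G_a$ is a product of blocks of scale at least $\ell$. The total number of blocks is $10T+j$.

We say that $f\in\Dcal$ \emph{executes} a sequence $(G_1,\dots,G_7)$ at scale $\sigma$ with period $q$ if two conditions hold. First, the discs $f^m(\sigma D)$, $0\le m<q$, are pairwise disjoint. Second, there are integers $0=t_0<\dots<t_7=q$ and maps $\iota_a(z)=z_a+\sigma z$, with $z_0=z_7=0$, such that
\[
 f^{t_a}\circ\iota_0=\iota_a\circ G_a\cdots G_1\qquad\text{on }D,\quad 1\le a\le7 .
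\]

In this situation, let $B_1,\dots,B_7\in\Dcal$ be supported in $D$, and put
\begin{equation}\label{eq:theta}
 \Theta=\prod_{a=1}^7\iota_aB_a\iota_a^{-1}.
\end{equation}
The factors have disjoint supports. Hence $\Theta f$ executes $(B_1G_1,\dots,B_7G_7)$, and $[\Theta]_r\le\sigma^{-r}\max_a[B_a]_r$.

\subsection{The inductive step}

\begin{lemma}\label{lem:step}
Suppose that $f$ executes $W(j,T,r)$ at scale $\sigma$ with period $q$. Let $W'=W(j',T',r')$ be another program. Put $\ell'=\mu^{j'}$ and $\sigma'=\sigma\ell\eta$. Let $p$ and $N$ be such that
\begin{equation}\label{eq:conditions}
 T\ge T_0(r),\qquad N\ge N_0(r,p),\qquad N(10T'+j')<3^{j-1},
\end{equation}
and
\begin{equation}\label{eq:size}
 \eps:=\max\bigl\{c_re^{-T}(\sigma\ell\ell')^{-r},\ N^{-p}(\sigma'\ell')^{-r}\bigr\}\le1 .
\end{equation}
Then there is $\Theta\in\Dcal$, supported in the orbit of $\sigma D$, with the following properties.
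\begin{enumerate}
\item[(a)] $[\Theta]_r\le\eps$.
\item[(b)] $\Theta f$ has the floors $(\sigma\mu^i,3^iq,\mu)$ for $0\le i<j-1$, and the floor $(\sigma\mu^{j-1},3^{j-1}q,\mu\eta)$.
\item[(c)] $\Theta f$ executes $W'$ at scale $\sigma'$ with period $3^jq$.
\end{enumerate}
\end{lemma}

\begin{proof}[\bf Proof of Lemma~\ref{lem:step}]
Write $W'=(G_1',\dots,G_7')$ and $F'=G_7'\cdots G_1'$. Put $n=N(10T'+j')$, so that $n<k$. Apply \eqref{eq:block} to each block of $W'$, in the order in which the blocks act. We obtain maps
\[
 M_m=E_mC_m,\qquad 0\le m<n,
\]
supported in $[-8,8]^2$. Here $C_m$ is a switch with $\|C_m\|_r\le\ell'^{-r}$, and $[E_m]_r\le\ell'^{-r}N^{-p}$. We have $E_m=\id$ except at the end of a block. There are integers $0<m_1<\dots<m_6<n$ such that
\begin{equation}\label{eq:moves}
 M_{m_a-1}\cdots M_0=G_a'\cdots G_1'\quad(a\le6),\qquad M_{n-1}\cdots M_0=F'.
\end{equation}

By \eqref{eq:size}, Lemma~\ref{lem:amplify} applies to each $C_m$. It gives maps $\beta_{1,m},\dots,\beta_{5,m}$. Define
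\[
 B_a=\prod_{m<n}\beta_{a,m}^{c_m,\ell}\quad(a\le5),\qquad
 B_6=\prod_{m<n}E_m^{c_m,\ell\eta},\qquad B_7=\id .
\]
In each product, the $m$-th factor is supported in $c_m+\Delta$. Define $\Theta$ by \eqref{eq:theta}. Then (a) follows from \eqref{eq:size}.

Apply \eqref{eq:amplify} in each disc $c_m+\Delta$ with $m<n$. Elsewhere the powers of $S$ cancel. So the return map of $\Theta f$ to $\sigma D$, in the coordinate $\iota_0$, is
\[
 B_7G_7\cdots B_1G_1=F\Gamma,\qquad \Gamma=\prod_{m<n}M_m^{c_m,\ell\eta}.
\]
The map $\Gamma$ is supported in the orbit of $\Delta$. Hence $F\Gamma$ has the first $j-1$ floors of $F$.

For $m\le k-2$, the map $F$ translates $c_m+\Delta$ onto $c_{m+1}+\Delta$. Therefore, on $\Delta$,
\begin{equation}\label{eq:running}
 (F\Gamma)^m=c_m+(M_{m-1}\cdots M_0)^{0,\ell\eta}\qquad(0\le m\le n),
\end{equation}
and
\begin{equation}\label{eq:return}
 (F\Gamma)^k=P_{\mu\eta}^{0,\mu^{j-1}}\circ(F')^{0,\ell\eta}.
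\end{equation}
The last factor in \eqref{eq:return} is supported in the island $\ell\eta D$. This gives the last floor, and (b) follows.

We now follow the disc $\ell\eta D$. By \eqref{eq:moves} and \eqref{eq:running}, at time $m_a$ it is the round disc $c_{m_a}+\ell\eta D$, and it has been transformed by $G_a'\cdots G_1'$. At time $k$ it has been transformed by $F'$, and it is the island of $\Delta$ centered at $\mu^{j-1}e_1$.

During the next $2k$ steps it stays at distance at least $\mu^{j-1}/4-\ell\eta\ge24\ell$ from all the points $c_m$. So it avoids the support of $\Gamma$ and moves by translations. At time $3k=3^j$ it returns to $\ell\eta D$. Its $3k$ images are pairwise disjoint. Thus (c) holds with the times $qm_1,\dots,qm_6,3^jq$.
\end{proof}

\subsection{Choice of the parameters}

\begin{proof}[\bf Proof of Theorem~\ref{thm:tower}]
We will choose integers $r_n\ge2$ with $r_n\le r_{n+1}\le r_n+1$, and an integer $j_0$. They determine
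\begin{gather*}
 j_{n+1}=10r_nj_n,\qquad T_n=\lceil4r_nj_{n+1}\log(1/\mu)\rceil,\\
 N_n=2^{j_n},\qquad p_n=1+\lceil110r_n^3\log_2(1/\mu)\rceil .
\end{gather*}
Put $W_n=W(j_n,T_n,r_n)$.

Consider the passage from $W_n$ to $W_{n+1}$. We drop the index $n$ and use primes for $n+1$. Suppose that the scale satisfies $\sigma\ge\mu^{j'}$. Since $\ell\ge\ell'=\mu^{j'}$, we have
\[
 c_re^{-T}(\sigma\ell\ell')^{-r}\le c_r\mu^{rj'}.
\]
Also $\eta\ge e^{-2T}\ge\mu^{9rj'}$. Hence
\[
 \sigma'\ge\mu^{(9r+2)j'}\ge\mu^{10rj'}\ge\mu^{j''}.
\]
So the assumption on the scale is reproduced. Next,
\[
 N^{-p}(\sigma'\ell')^{-r}\le2^{-pj}\mu^{-11r^2j'}=2^{-pj}\mu^{-110r^3j}\le2^{-j}.
\]
Finally, $10T'+j'$ is at most $j$ times a constant which depends only on $r$. Thus there is a number $J(r)$ such that, for $j\ge J(r)$, the conditions \eqref{eq:conditions} hold and $\eps\le2^{-j}$ in \eqref{eq:size}.

Take $r_0=2$ and $j_0\ge\max(2,J(2))$. Put $r_{n+1}=r_n+1$ if $j_{n+1}\ge J(r_n+1)$, and $r_{n+1}=r_n$ otherwise. Then $j_n\ge J(r_n)$ for every $n$, and $r_n\to\infty$.

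It remains to start the induction. The map $F_{2,\mu}$ moves the disc $\mu^2D$ by translations, with period $9$. So it executes $(\id,\dots,\id)$ at scale $\mu^2$. Use \eqref{eq:theta} with the members of $W_0$ as the $B_a$. We obtain a map $f_0$ which has the floors $(1,1,\mu)$ and $(\mu,3,\mu)$, and which executes $W_0$ at scale $\mu^2\ge\mu^{j_1}$ with period $9$. No smallness is needed at this stage.

Lemma~\ref{lem:step} now gives maps $f_{n+1}=\Theta_nf_n$ with $[\Theta_n]_{r_n}\le2^{-j_n}$. Thus $\sum_n[\Theta_n]_r<\infty$ for every $r$. The maps $f_n$ therefore converge in $C^\infty$ to an area-preserving map $f$ which is the identity outside $D$. It is a proper local diffeomorphism of the plane, so $f\in\Dcal$.

Each step adds $j_n$ consecutive floors. All later perturbations are supported in the orbit of the island of the last of these floors. Hence every floor persists in the limit.
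\end{proof}

\section{Removing the degenerate circles}\label{sec:circles}

Let $f$ be given by Theorem~\ref{thm:tower}. Let $\Ucal_i$ be the orbit of $\sigma_iD$. It consists of $3^i$ disjoint discs, which are permuted cyclically. So no periodic point lies in all the sets $\Ucal_i$. By Lemma~\ref{lem:hyperbolic}, the only non-hyperbolic periodic points in $D$ lie on the orbits of the circles $\Sigma_i=\sigma_i\partial D$. We now treat the circles with $i\ge1$.

\begin{proposition}\label{prop:circles}
There is a map $f_*\in\Dcal$, supported in $D$, with the following properties.
\begin{enumerate}
\item[(a)] It preserves $Z_{\tau_0}$. There it is conjugate to a model map whose outer profile is $g_\infty$. The conjugacy is isotopic to the identity and is supported in thin collars of the islands.
\item[(b)] Every periodic point in the three closed islands is hyperbolic and satisfies $|\rho|\le3/2$.
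\end{enumerate}
\end{proposition}

\begin{proof}[\bf Proof of Proposition~\ref{prop:circles}]
Fix $i\ge1$, and use the coordinate $\zeta=z/\sigma_i$ near $\Sigma_i$. On the inner side, $f^{3^i}$ is $P_{\tau_i}$. On the outer side, it is the third iterate of a copy of $P_{\tau_{i-1}}$. So near $\Sigma_i$ it is the time-one map of an autonomous Hamiltonian $K_i$. This function is flat along $\Sigma_i$ from both sides, and hence smooth. Put
\[
 K_i'=K_i+\alpha_i\,\chi_i(|\zeta|^2-1)\,(|\zeta|^2-1)\sin\arg\zeta,
 \qquad \Theta_i=\phi_{K_i}^{-1}\circ\phi_{K_i'}^1 .
\]
Here $\chi_i$ is an even cutoff function equal to $1$ near $0$. On each side of $\Sigma_i$, the passage from $K_i$ to $K_i'$ is the modification \eqref{eq:modify} with $u_1=u_0$. The parameter is $\alpha_i$ on the inner side and $\alpha_i/3$ on the outer side.

The map $\Theta_i$ preserves $\Sigma_i$ and is supported in an annulus around it. Choose the supports of the $\chi_i$ so small that these annuli are pairwise disjoint. We also require that the $i$-th annulus misses $\Ucal_{i+1}$, lies in the interior of $\sigma_{i-1}D$, and meets $\Ucal_i$ only in $\sigma_iD$. Then choose $\alpha_i>0$ so small that both modified functions are profiles and that $[\Theta_i]_i\le2^{-i}$ in the original coordinate. The product of all the $\Theta_i$ belongs to $\Dcal$. Put
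\[
 f_*=f\circ\prod_{i\ge1}\Theta_i .
\]
This map permutes the discs of each $\Ucal_i$ in the same way as $f$.

Near $\Sigma_i$, the return map of $f_*$ is $\phi_{K_i'}^1$. On $\Sigma_i$, the flow of $K_i'$ is $\frac{d}{dt}\arg\zeta=-2\alpha_i\sin\arg\zeta$. So there are exactly two periodic points on this circle. Both are hyperbolic.

On $\sigma_iZ_{\tau_i}$, the return map of $f_*$ is $P_{\tau_i}^{0,\sigma_i}\Theta_i\Theta_{i+1}$, where $\Theta_0=\id$. We claim that it is conjugate to the model map with the modified profiles. Near the outer boundary the two maps coincide. Near the islands, let $\phi$ and $\tilde\phi$ be the local time-one maps for the old and the new profile. Then $\Theta_{i+1}=\phi^{-3}\tilde\phi^3$ near the island at $e_0$. Define a map which is $\tilde\phi^{-2}\phi^2$ near the island at $e_1$, is $\tilde\phi^{-1}\phi$ near the island at $e_2$, and is the identity elsewhere. Direct substitution in the three charts shows that it is the required conjugacy. For $i=0$ this proves (a).

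Every periodic point in $\Ucal_1$ lies on the orbit of a circle $\Sigma_i$ or of an open zone, with $i\ge1$. So it is hyperbolic, by the above and by Lemma~\ref{lem:hyperbolic}.

It remains to estimate $\rho$. Lemma~\ref{lem:model} and induction on $i$ show that, for the map $f$, we have $\rho=0$ on $\Sigma_i$. So near $\Sigma_i$ the lift of $Df^{3^i}$ is the one given by the flow of $K_i$. Consequently, the lift of $Df_*^{3^i}$ is the one given by the flow of $K_i'$. The two periodic points on $\Sigma_i$ thus have $\rho=0$, and on the $i$-th zone the lift is normalized as in Lemma~\ref{lem:rotation}. That lemma gives $|\rho|\le\frac32\cdot3^{-i}$ there.
\end{proof}

\section{Proof of the main theorems}\label{sec:mainproof}

Only the outer circle remains. Near $\partial D$, the map $f_*$ is the time-one map of $H_\partial=\kappa g_\infty(u)\sin\vartheta$, in the coordinates \eqref{eq:collar}. Let $H_0$ be supported in $D$ and equal to $H_\partial$ near $\partial D$. The map $\phi_{H_0}^{-1}f_*$ is supported in the open disc. So it is generated by a Hamiltonian $k_t$ which is supported there and vanishes for $t$ near $0$ and $1$. Then $f_*$ is the time-one map of
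\[
 h_t=H_0+k_t\circ\phi_{H_0}^{-t}.
\]
This function extends to a smooth $1$-periodic function of $t$. It is supported in $D$ and equals $H_\partial$ near $\partial D$.

Let $R\ge1$, and write $\theta=\arg\zeta$. Modify $g_\infty$ by \eqref{eq:modify}, with $u_1=b/2+1-R^2$. This changes the Hamiltonian on the disc $RD$ to
\begin{equation}\label{eq:hR}
 h_t+\alpha\chi\cdot(|\zeta|^2-R^2)\sin\theta,
\end{equation}
where $\chi=1$ for $|\zeta|\ge1$. We take first $\delta$ and then $\alpha$ small. The time-one map of \eqref{eq:hR} agrees with $f_*$ on the three islands. Outside them it is conjugate to a model map. By Proposition~\ref{prop:circles} and Lemmas~\ref{lem:hyperbolic} and \ref{lem:rotation}, all its periodic points with $|\zeta|<R$ are hyperbolic and satisfy $|\rho|\le3/2$.

\begin{proof}[\bf Proof of Theorem~\ref{thm:surface}]
Take $R=1$. On $\partial D$, the flow of \eqref{eq:hR} is $\dot\theta=-2\alpha\sin\theta$. So there are exactly two periodic points on the boundary, and both are hyperbolic. This proves the theorem for the disc.

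Glue two copies of $D$ along their boundaries. As collar coordinates, use $(v,\omega)=(|\zeta|^2-1,\theta)$ on the first copy and $(v,\omega)=(1-|\zeta|^2,-\theta)$ on the second. The area form is $\frac12dv\wedge d\omega$ on both sides. On both sides the Hamiltonian is $\alpha v\sin\omega$ plus a function which is flat along $\{v=0\}$. So the two maps define a smooth area-preserving map of the sphere. All its periodic points are hyperbolic.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm:main}]
We take $R\ge4$ large, and then $\alpha$ small. Put $a=\alpha/2\pi$.

\step{Step 1. A correction near the boundary.}
Let $\chi_1(|\zeta|)$ vanish for $|\zeta|\le R/2$ and equal $1$ near $|\zeta|=R$. Replace \eqref{eq:hR} by
\[
 h_t^*=h_t+\alpha\chi\cdot\frac{(|\zeta|^2-R^2)\sin\theta}{1+a\chi_1\sin\theta}.
\]
The change is supported in the annulus $R/2\le|\zeta|\le R$. It has the form $\alpha^2(R^2-|\zeta|^2)\sin^2\theta$ times a function which is bounded in $C^\infty$, uniformly in $\alpha$.

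On this annulus, $|s|^2=(\alpha/\kappa)(R^2-|\zeta|^2)$, and the old vector field is $\alpha(s_1,-s_2)$. The change adds functions to $\frac{d}{dt}\log|s|$ and to $\dot\vartheta$ which are $O(\alpha^2)$ in $C^1$ on the closed annulus. So the derivative of the vector field in the coordinates $s$ changes by $O(\alpha^2)$. Hence
\[
 \frac{d}{dt}Q(\xi)=\bigl(2\alpha+O(\alpha^2)\bigr)|\xi|^2>0 .
\]
The rays $\vartheta=0$ and $\vartheta=\pi$ remain invariant. The proofs of Lemmas~\ref{lem:hyperbolic} and \ref{lem:rotation} use only these two properties of the flow near $p_\infty$. Therefore every periodic point of the time-one map of $h^*_t$ in $\{|\zeta|<R\}$ is hyperbolic and satisfies $|\rho|\le3/2$.

\step{Step 2. The hypersurface.}
On $\C^2$ we use coordinates $(w,\zeta)$, with $I=\pi|w|^2$ and $2\pi t=\arg w$. The symplectic form is $dI\wedge dt+dx\wedge dy$. Define
\[
 \Kcal(t,\zeta)=2\pi(R^2-|\zeta|^2)+h_t^*(e^{-4\pi it}\zeta).
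\]
For our choice of $R$ and $\alpha$, this function is positive on $\{|\zeta|<R\}$. Let $Y$ be the closure of the graph $\{I=\Kcal(t,\zeta),\ |\zeta|<R\}$. It is the union of this graph and the circle $\gamma_0=\{w=0,\ |\zeta|=R\}$.

Near $\gamma_0$, the equation of $Y$ is $I\,(1+a\sin(\theta-4\pi t))=2\pi(R^2-|\zeta|^2)$. Equivalently,
\begin{equation}\label{eq:binding}
 |w|^2+2|\zeta|^2+a\,\frac{\operatorname{Im}(\zeta\bar w^2)}{|\zeta|}=2R^2 .
\end{equation}
This is a regular level set of a smooth function. So $Y$ is a closed connected $C^\infty$ hypersurface.

The derivative of $I-\Kcal$ along the radial Liouville field is, on the graph,
\[
 \Kcal-\tfrac12\zeta\cdot\nabla_\zeta\Kcal=2\pi R^2+O(1)+O_R(\alpha).
\]
Here the term $O(1)$ comes from $h_t$ and does not depend on $R$. So this derivative is positive. By \eqref{eq:binding}, $Y$ is also transverse to the radial field along $\gamma_0$. Hence $Y$ is star-shaped. After scaling by $1/R$, its $C^1$-distance from the ellipsoid $\{|w|^2+2|\zeta|^2=2\}$ is $O(1/R)+O_R(\alpha)$.

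\step{Step 3. The closed characteristics.}
On $Y\setminus\gamma_0$, the characteristics are the integral curves of $\partial_t+X_{\Kcal}$. The flow of $\Kcal$ is $e^{4\pi it}$ times the flow of $h_t^*$. So the return map to the disc $\{t=0\}$ is the time-one map of $h_t^*$. By Step 1, every closed characteristic in $Y\setminus\gamma_0$ is hyperbolic.

The circle $\gamma_0$ is also a closed characteristic. Consider the Hamiltonian flow of the left side of \eqref{eq:binding}. Along $\gamma_0$, the angle $\theta$ has speed $-4$. The linearized flow in the $w$-plane is generated by $|w|^2+a\operatorname{Im}(e^{i\theta}\bar w^2)$. Put $w=e^{i\theta/2}v$. In the coordinate $v$, the Hamiltonian is $a\operatorname{Im}(\bar v^2)$, which generates a hyperbolic linear flow. After one period the frame has turned by $\pi$. Hence $\gamma_0$ is negative hyperbolic.

\step{Step 4. The Conley--Zehnder indices.}
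Replacing $h_t^*$ by smaller multiples of its two terms deforms $Y$ to the ellipsoid $\{|w|^2+2|\zeta|^2=2R^2\}$ through hypersurfaces of the same form. On the ellipsoid, in a global trivialization of the contact structure, the circle $\{w=0\}$ has rotation number $3/2$ and the circle $\{\zeta=0\}$ has rotation number $3$.

The rotation number of $\gamma_0$ is continuous during the deformation, and it is a half-integer throughout. So it equals $3/2$. The $m$-th iterate of $\gamma_0$ thus has index $3m$.

On $Y\setminus\gamma_0$, the coordinate $\zeta$ trivializes the normal bundle of the flow. Along a loop, this trivialization differs from the global one by a fixed integer multiple of the degree of $t$. The integer does not change during the deformation. On the ellipsoid, the circle $\{\zeta=0\}$ has rotation number $2$ in the coordinate $\zeta$. So the integer is $1$.

Consider a periodic orbit which crosses $\{t=0\}$ exactly $m\ge1$ times. Its rotation number in the coordinate $\zeta$ is $m(2+\rho)$. In the global trivialization it is $m(3+\rho)\ge3m/2$. The orbit is hyperbolic, so its index is at least $3m\ge3$. Therefore $Y$ is dynamically convex, and the proof is complete.
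\end{proof}

\end{document}
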